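\documentclass[10pt]{amsart}
\usepackage[hmargin=3.4cm,vmargin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathbb V}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\newcommand{\RR}{\mathscr R}
\newcommand{\Hol}{\mathscr H}
\newcommand{\cris}{\mathrm{cris}}

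\title[Selmer groups of Siegel modular forms of level one]{Selmer groups of Siegel modular forms of genus two and level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a cuspidal Hecke eigenform for $\Sp(4,\Z)$ of weight $\Sym^j\otimes\det^k$ with $k$ odd, so that its spinor $L$-function vanishes at the centre. We prove that for every such $F$ the central $3$-adic Bloch--Kato Selmer group has dimension exactly one. For even $k$, Saito--Kurokawa lifts aside, the dimension is $0$ or $2$. The proof shows that the cohomology of all symplectic local systems on $\A_2$ is Eisenstein modulo $3$, and establishes the parity conjecture for Eisenstein representations at regular primes. As an application, the symmetric cube of every elliptic cusp eigenform of level one has Selmer rank one at $3$, $5$ and $7$.
\end{abstract}

\maketitle

\section{Introduction}

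Let $f$ be a cuspidal eigenform for $\SL(2,\Z)$. Its Galois representation $\rho_f$ is a constituent of the cohomology of a local system on the moduli stack $\A_1$ of elliptic curves. Once such constituents are known, one asks what extensions they admit. The conjecture of \cite{bk} predicts the answer. Make the Tate twist which renders $\rho_f$ self-dual. Then the extensions of the trivial representation by $\rho_f$ which have good reduction everywhere form a vector space, the \emph{Selmer group}, and its dimension should be the order of vanishing of the $L$-function of $f$ at the centre.

For the moduli stack $\A_2$ of principally polarized abelian surfaces, the constituents were determined in \cite{petersen}, in every degree and for every local system $\V_{a,b}$. The new ones are the $4$-dimensional representations $\rho_F$ of Siegel cusp forms. That theorem holds up to semisimplification. Remark 2.3 of the same paper turns to extensions, and leaves open whether the central order of vanishing can exceed one for an elliptic cusp form of level one. For weights divisible by $4$ this has just been settled: the central value is never zero \cite{jin}, and so the Selmer group vanishes by \cite{kato}.

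Here we treat the question on extensions for the representations $\rho_F$ themselves. If $F$ has weight $\Sym^j\otimes\det^k$, then the sign of its functional equation is $(-1)^k$, so extensions are expected whenever $k$ is odd. Our main theorem says that \emph{for every eigenform of odd weight $k$ the $3$-adic Selmer group has dimension exactly one}. There is no hypothesis on $F$.

The known results for such representations are of three kinds. Euler systems give upper bounds, under assumptions on the Galois image, provided that an $L$-value or a cycle class is known to be nonzero \cite{lz,sweeting}. Deformations of Eisenstein or endoscopic forms on unitary groups give lower bounds over imaginary quadratic fields \cite{su,bc}. Finally, the validity of the parity conjecture is constant in suitable $p$-adic families \cite{nekovarparity,px}. We know of no earlier determination of the Selmer rank for even one form of level one and sign $-1$, such as Igusa's form $\chi_{35}$.

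The theorem has limits. It concerns the prime $3$. It does not show that the extension comes from an algebraic cycle, nor that the zero of the $L$-function is simple. For even $k$ it leaves the two possibilities $0$ and $2$.

The proof has three steps. First we show that all the cohomology of $\A_2$ is Eisenstein modulo $3$, by pulling back to a hyperplane arrangement. As $3$ is a regular prime, it follows that the global Galois cohomology of $\rho_F$ is a Lagrangian plane in the local cohomology at $3$, which is a quadratic space of dimension four. The Selmer group is the intersection of this plane with a second Lagrangian plane, that of the crystalline classes; this way of viewing Selmer groups is familiar from \cite{pr}. Now Lagrangian planes are the lines on a quadric surface, and two lines from opposite rulings meet in exactly one point. So in dimension four, and for sign $-1$, parity determines the rank.

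The last and longest step is to find the rulings. We spread the two Lagrangians over a disc of cyclotomic twists, and read off the ruling from a winding number on the boundary circle. One winding number is computed modulo $p$, and the other from a triangulation. The closest earlier result is \cite{bkno}, where the two isotropic lines are identified in terms of $\varepsilon$-factors for representations of dimension two; we do not use it. The reduction to residual characters is in the spirit of \cite{gv}. The estimate in \S\ref{norm} is adapted from the proof of \cite[Theorem 3.1.1]{kpx}, and the idea that local signs should be visible on the module $D^{\psi=0}$ is present in \cite{nakamura}.

Section \ref{results} states the results and their applications. Section \ref{resume} collects what we need about Galois cohomology and $(\varphi,\Gamma)$-modules. Section \ref{regular} proves the parity theorem. Section \ref{atwo} deals with $\A_2$ and completes the proof.

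\section{Statement of results}\label{results}

Let $p$ be an odd prime and $E$ a finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. We write $\chi$ for the cyclotomic character and $\omega$ for its reduction. Our convention is that $\chi$ has Hodge--Tate weight $+1$. If $V$ is a representation of $G$ over $E$ which is crystalline at $p$, its Selmer group $H^1_f(\Q,V)\subset H^1(G,V)$ consists of the classes of those extensions of $E$ by $V$ which are crystalline at $p$.

Let $F$ be a cuspidal eigenform for $\Sp(4,\Z)$ of weight $\Sym^j\otimes\det^k$, with $k\geq3$. Then $j$ is even. Put $w=j+2k-3$. Choose any embedding of the field of Hecke eigenvalues in a sufficiently large $E$, and let $\rho_F$ be the attached representation of \cite{weissauer}. Its Hodge--Tate weights are $0$, $2-k$, $1-j-k$ and $-w$. The self-dual twist is
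$$ V_F=\rho_F\left(\tfrac{w+1}{2}\right). $$
Saito--Kurokawa lifts occur only when $j=0$ and $k$ is even. So the first part of the following theorem covers all eigenforms of odd weight $k\geq 3$.

\begin{thm}\label{main}
Let $p=3$, and suppose that $F$ is not a Saito--Kurokawa lift. Then:
\begin{enumerate}[\scshape(1)]
\item If $k$ is odd, then $\dim H^1_f(\Q,V_F)=1$.
\item If $k$ is even, then $\dim H^1_f(\Q,V_F)$ is $0$ or $2$.
\item For every integer $m$ we have $H^2(G,\rho_F(m))=0$ and $\dim H^1(G,\rho_F(m))=2$. Moreover
$$\dim H^1_f(\Q,\rho_F(m))=\begin{cases}0 & m\leq0,\\ 2 & m\geq w+1.\end{cases}$$
\end{enumerate}
\end{thm}

Thus for odd $k$ there is, up to isomorphism, exactly one nonsplit extension of the trivial representation by $V_F$ which is unramified away from $3$ and crystalline at $3$.

We call a finitely generated $\OO$-module with continuous $G$-action \emph{Eisenstein} if all its simple subquotients are powers of $\omega$. A representation of $G$ over $E$ is Eisenstein if a stable lattice is. This class is closed under subquotients, extensions, duals and tensor products. Theorem \ref{main} is a consequence of the next two results. In the first, $\V_{a,b}$ is the local system of highest weight $a\geq b\geq0$, normalized as in \cite{petersen}.

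\begin{thm}\label{eisenstein}
For $p=3$, the representation $H^i_c(\A_2,\V_{a,b})$ is Eisenstein for all $i$, $a$ and $b$.
\end{thm}

\begin{thm}\label{parity}
Let $p$ be an odd regular prime. Let $V$ be an Eisenstein representation of $G$ of dimension $2n$, with a perfect equivariant alternating pairing $V\times V\to E(1)$. Suppose that $V$ is crystalline at $p$ and that no eigenvalue of $\varphi$ on $D_\cris(V)$ lies in $p^\Z$. Let $h_1,\ldots,h_n$ be the positive Hodge--Tate weights of $V$. Then $\dim H^1(G,V)=n$, and
$$\dim H^1_f(\Q,V)\equiv h_1+\cdots+h_n\pmod 2.$$
\end{thm}

The number $(-1)^{h_1+\cdots+h_n}$ is the root number of $V$, since only the real place contributes to it. So this is the parity conjecture for $V$.

\begin{rem}
Part (2) of Theorem \ref{main} cannot be sharpened using only the hypotheses of Theorem \ref{parity}. They are satisfied by the sum of the self-dual twists of the representations attached to the elliptic cusp forms of weights $18$ and $22$. This sum has four distinct Hodge--Tate weights, and its Selmer group has dimension two.
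\end{rem}

\subsection{Applications to elliptic cusp forms and to $L$-functions}

Let $f$ be a cuspidal eigenform for $\SL(2,\Z)$ of weight $2h$, and let $p\in\{3,5,7\}$. Then $V_f=\rho_f(h)$ is Eisenstein \cite{serre}. It is crystalline, and its Frobenius eigenvalues are Weil numbers of odd weight \cite{scholl}. We obtain the following consequences.

\begin{enumerate}
\item \emph{The Selmer group of $(\Sym^3V_f)(-1)$ has dimension exactly one, for every $f$.} Indeed Theorem \ref{parity} applies with $n=2$, and the positive weights $3h-1$ and $h$ have odd sum.
\item The case $n=1$ says that $H^1_f(\Q,V_f)$ has dimension $1$ for odd $h$ and $0$ for even $h$. So at these primes the group of extensions in \cite[Remark 2.3]{petersen}, taken with good reduction everywhere, is a line. The even case also follows from \cite{jin,kato}.
\item Normalize the spinor $L$-function of $F$ so that its functional equation relates $s$ and $w+1-s$. The Bloch--Kato conjecture predicts that $\dim H^1_f(\Q,\rho_F(m))$ is its order of vanishing at $w+1-m$. The Euler product is nonzero for $s\geq w+1$, and the factor $\Gamma_\C(s)\Gamma_\C(s-k+2)$ then forces a zero of order exactly two at each integer $s\leq0$. So Theorem \ref{main}(3) proves this prediction at $p=3$ for all $m$ outside $[1,w]$. At the centre, for odd $k$, the prediction at $p=3$ becomes equivalent to the simplicity of the zero.
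\end{enumerate}

\section{R\'esum\'e of Galois cohomology and $(\varphi,\Gamma)$-modules}\label{resume}

Nothing in this section is new. Each subsection begins with its sources.

\subsection{Duality}\label{duality} \cite{nsw,bk}
For a representation $V$ of $G$ over $E$ or $\F$ one has
$$\dim H^0(G,V)-\dim H^1(G,V)+\dim H^2(G,V)=-\dim V^-,$$
where $V^-$ is the $(-1)$-eigenspace of complex conjugation. For a finite $\OO$-module $M$ with $G$-action, the kernel of $H^1(G,M)\to H^1(\Q_p,M)$ is dual to a subgroup of $H^2(G,M^\vee(1))$. If $V$ is crystalline and $H^0(\Q_p,V)=0$, then the space $H^1_f(\Q_p,V)$ of crystalline classes has dimension equal to the number of positive Hodge--Tate weights.

A perfect alternating pairing $V\times V\to E(1)$ induces a perfect \emph{symmetric} pairing on $H^1(\Q_p,V)$. The subspace $H^1_f(\Q_p,V)$ is Lagrangian, and the image of $H^1(G,V)$ is isotropic.

For Lagrangians $P$ and $Q$ in a nondegenerate quadratic space of dimension $2n$, put $d(P,Q)=n-\dim(P\cap Q)$. Any isometry carrying $P$ to $Q$ has determinant $(-1)^{d(P,Q)}$. In particular, for three Lagrangians,
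\begin{equation}\label{triangle}
d(P,R)\equiv d(P,Q)+d(Q,R)\pmod2.
\end{equation}

\subsection{Iwasawa cohomology}\label{iwasawa} \cite{nekovarselmer}
Write $\Gal(\Q(\mu_{p^\infty})/\Q)=\Delta\times\Gamma$, with $\Delta$ of order $p-1$. Let $\gamma\in\Gamma$ and $\sigma\in\Delta$ be defined by $\chi(\gamma)=1+p$ and $\chi(\sigma)=-1$. Put $T=\gamma-1$ and $\Lambda=\OO[[T]]$, and let $\iota$ be the involution $\gamma\mapsto\gamma^{-1}$. For a finitely generated $\OO$-module $M$ with $G$-action, set
$$\HH(M)=H^1(G,M\otimes\Lambda),\qquad \HH_p(M)=H^1(\Q_p,M\otimes\Lambda).$$
These are the inverse limits of $H^1$ along the cyclotomic $\Z_p$-extension, and are finitely generated over $\Lambda$. The analogous groups $H^0$ vanish, and the local $H^2$ is finitely generated over $\OO$. Specializing $\Lambda$ at a character $\eta$ of $\Gamma$ replaces $V\otimes\Lambda$ by a twist of $V$, which we denote $V_\eta$.

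An equivariant pairing $M\times M'\to\OO(1)$ induces, functorially, a pairing
$$\langle\ ,\ \rangle\colon\HH_p(M)\times\HH_p(M')\to\Lambda.$$
It is linear in the first variable and $\iota$-semilinear in the second, and it specializes to the Tate pairings. It is Hermitian if $M=M'$ and the given pairing is alternating. The same holds over $\F$, compatibly with reduction. If $M$ and $M'$ are $\F$-vector spaces in perfect duality, then local duality over $\F[[T]]$ shows that the pairing is perfect modulo torsion.

\subsection{$(\varphi,\Gamma)$-modules}\label{phigamma} \cite{cc98,cc99,liu}, \cite[\S\S3.1, 4.3, 4.4]{kpx}
Our $(\varphi,\Gamma)$-modules carry an action of $\Delta\times\Gamma$. The variable is $X$, with $\varphi(1+X)=(1+X)^p$ and $g(1+X)=(1+X)^{\chi(g)}$. Every element of a $(\varphi,\Gamma)$-module is uniquely of the form $z=\sum_{i=0}^{p-1}(1+X)^i\varphi(z_i)$, and $\psi(z)=z_0$. We put
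$$\Col(z)=z_1=\psi\big((1+X)^{-1}z\big),\qquad \theta=(1+X)\gamma-1.$$
Since $\gamma(1+X)=(1+X)\varphi(1+X)$, we have
\begin{equation}\label{equivariance}
\Col(Tz)=\theta\Col(z).
\end{equation}
If $\psi(z)=z$, then $(1-\varphi)z=\sum_{i\geq1}(1+X)^i\varphi(z_i)$. The group $\Delta$ permutes the corresponding $p-1$ summands simply transitively. So for $\Delta$-invariant $z$, to know $\Col(z)$ is to know $(1-\varphi)z$. Thus $\Col$ is a form of the Coleman map.

Let $\mathbf D(M)$ be Fontaine's \'etale $(\varphi,\Gamma)$-module of $M$. There is a functorial isomorphism $\HH_p(M)=\mathbf D(M)^{\psi=1,\Delta}$. If $M$ is a lattice in $V$, then this module lies in the overconvergent submodule $\mathbf D^\dagger(M)$. The latter is free over the ring of Laurent series with coefficients in $\OO$ which converge on some annulus $r_0\leq|X|<1$, and its reduction is $\mathbf D(M/\varpi)$.

Extending scalars to the Robba ring $\RR$ gives a $(\varphi,\Gamma)$-module $D(V)$. Its cohomology is that of $V$, compatibly with cup products. Let $\Hol$ be the ring of power series in $T$ over $E$ which converge on the open unit disc. It acts by continuity on any $(\varphi,\Gamma)$-module $D$ over $\RR$, and we put $\HH_p(D)=D^{\psi=1,\Delta}$. Then
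\begin{equation}\label{comparison}
\HH_p(D(V))=\Hol\otimes_\Lambda\HH_p(M).
\end{equation}
If $\psi-1$ is surjective on $D$, then $H^2(D_\eta)=0$ for every $\eta$, and the fibre of $\HH_p(D)$ at $\eta$ is $H^1(D_\eta)$.

\subsection{Triangulations}\label{triangulations} \cite[\S2.4]{bc}, \cite[\S2]{chenevier}, \cite[\S1.4]{benois}
A character $\delta$ of $\Q_p^\times$ defines a module $\RR(\delta)=\RR e_\delta$, with $\varphi e_\delta=\delta(p)e_\delta$ and $ge_\delta=\delta(\chi(g))e_\delta$. Let $\RR^+\subset\RR$ be the subring of power series, and suppose $\delta(p)\notin p^\Z$. Then $\psi-1$ is bijective on $\RR e_\delta/\RR^+e_\delta$, and $1-\varphi$ is bijective on $\RR^+e_\delta$. Hence $\psi-1$ is surjective on $\RR(\delta)$, and $1-\varphi$ identifies $\RR(\delta)^{\psi=1}$ with $(\RR^+e_\delta)^{\psi=0}$. The latter is free over $\Hol[\Delta]$ on $(1+X)e_\delta$. It follows that $\HH_p(\RR(\delta))$ is free of rank one over $\Hol$, on a generator $y$ with $\Col(y)=e_\delta$.

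Let $V$ be crystalline. A complete $\varphi$-stable flag in $D_\cris(V)$ determines a complete flag of saturated submodules $D_i\subset D(V)$. The graded pieces are of the form $\RR(\delta_i)$, where $\delta_i(x)=x^{k_i}$ for $x\in\Z_p^\times$. The $k_i$ are the Hodge--Tate weights of $V$ in some order, and the $\delta_i(p)p^{-k_i}$ are the eigenvalues of $\varphi$. If none of these lies in $p^\Z$, then the modules involved have no $H^0$, and both $H^1$ and $H^1_f$ are exact on $0\to D_i\to D(V)\to D(V)/D_i\to0$. Consequently
\begin{equation}\label{benois}
\dim\big(H^1(D_i)\cap H^1_f(\Q_p,V)\big)=\dim H^1_f(D_i)=\#\{l\leq i: k_l\geq1\}.
\end{equation}

\section{The case of a regular prime}\label{regular}

In this section $p$ is an odd regular prime, and we prove Theorem \ref{parity}.

\subsection{Eisenstein modules}

\begin{lem}\label{vanishing}
If $M$ is Eisenstein, then $H^2(G,M)=0$ and $H^1(G,M)\to H^1(\Q_p,M)$ is injective. Moreover $H^2(G,M\otimes\Lambda)=0$. Hence $\HH$ is exact on Eisenstein modules and commutes with specialization at characters of $\Gamma$.
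\end{lem}

\begin{proof}
The group $H^2(\Z[\mu_p,1/p],\mu_p)$ is an extension of the $p$-torsion in the Brauer group by the class group modulo $p$. The first vanishes because $\Q(\mu_p)$ is totally complex with one prime above $p$, and the second because $p$ is regular. So $H^2(G,\omega^i)=0$ for all $i$, and $H^2$ vanishes on all finite Eisenstein modules. For these, injectivity follows by \S\ref{duality}. Both statements pass to inverse limits. Finally $M\otimes\Lambda$ is an inverse limit of finite Eisenstein modules, since $\Gamma$ is a pro-$p$ group.
\end{proof}

Let $\xi$ be a power of $\omega$, with values in $\F$. Then $\mathbf D(\xi)=\F((X))e_\xi$, where $\varphi e_\xi=e_\xi$ and $ge_\xi=\xi(g)e_\xi$. Put
$$c(1)=1,\qquad c(\omega)=-1,\qquad c(\xi)=0\quad\text{otherwise.}$$
Note that $c(\xi)+c(\omega\xi^{-1})=0$.

\begin{lem}\label{characters}
\begin{enumerate}[\scshape(1)]
\item The map $\Col$ identifies $\HH_p(\xi)$ modulo torsion with $X^{c(\xi)}\F[[X]]e_\xi$. The multiples of $T^a$ correspond to $X^{c(\xi)+a}\F[[X]]e_\xi$. There is no torsion unless $\xi=1$.
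\item If $\xi$ is odd, then $\HH(\xi)\to\HH_p(\xi)$ is an isomorphism of free $\F[[T]]$-modules of rank one. If $\xi\neq1$ is even, then $\HH(\xi)=0$. The module $\HH(1)$ has length one.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\gamma(X)/X\equiv1\pmod{X^{p-1}}$ and $p\geq3$, the elements $\theta z$ and $Xz$ have the same leading term. So $\theta$ maps $X^a\F[[X]]e_\xi$ bijectively to $X^{a+1}\F[[X]]e_\xi$. The kernel of $\Col$ on $\HH_p(\xi)$ is $(\F e_\xi)^\Delta$, and by \eqref{equivariance} this is the torsion submodule. It remains to find the image.

Write $D^+=\F[[X]]e_\xi$. The image of $1-\varphi$ on $(D^+)^{\psi=1}$ consists of the $z\in(D^+)^{\psi=0}$ without constant term: a preimage is $\sum_{a\geq0}\varphi^a(z)$. If $\xi\neq1$, a $\Delta$-invariant element has no constant term. If $\xi=1$, the constant term of a $\Delta$-invariant $z\in(D^+)^{\psi=0}$ is $p-1$ times that of $z_1$. So $\Col$ maps $(D^+)^{\psi=1,\Delta}$ onto $D^+$ if $\xi\neq1$, and onto $XD^+$ if $\xi=1$.

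The operator $\psi$ fixes $X^{-1}$ and lowers the order of any higher pole. Hence the quotient of $\mathbf D(\xi)^{\psi=1}$ by $(D^+)^{\psi=1}$ is a line, on which $\Delta$ acts by $\xi\omega^{-1}$. It contributes only for $\xi=\omega$. In that case the image of $\Col$ is $\theta$-stable and contains $D^+$ with codimension one, so it is $X^{-1}D^+$.

(2) By Lemma \ref{vanishing}, the kernel and cokernel of $T$ on $\HH(\xi)$ are $H^0(G,\xi)$ and $H^1(G,\xi)$. The Euler characteristic formula gives their dimensions: $(0,1)$ for odd $\xi$, $(0,0)$ for even $\xi\neq1$, and $(1,1)$ for $\xi=1$. So $\HH(\xi)$ is respectively free of rank one, zero, and torsion. In the first case the map to $\HH_p(\xi)$ is nonzero modulo $T$, by the injectivity in Lemma \ref{vanishing}, and is therefore an isomorphism. The torsion of $\HH(1)$ is $H^0(G,\F((T))/\F[[T]])$, which has length one.
\end{proof}

\subsection{An index formula}\label{index}

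Fix a real number $0<r<1$ which is not a rational power of $p$. Let $K$ be the ring of series $f=\sum_{i\in\Z}f_iT^i$ over $E$ which converge on the circle $|T|=r$, with the norm $|f|=\max|f_i|r^i$. If $f\neq0$, the maximum is attained for a single $i$. We call it the \emph{winding number} $v(f)$. So $K$ is a complete valued field with residue field $\F$, and $|f|\in|E^\times|r^{v(f)}$. More generally, if a vector $z$ has norm in $|E^\times|r^a$, we write $v(z)=a$.

Let $A\subset K$ be the subring of power series. It is a principal ideal domain containing $\Hol$, and its units have winding number zero. The involution $\iota$ extends to an isometry of $K$ preserving $A$. The residue of $\iota(f)/f$ is $(-1)^{v(f)}$. Put $u=\gamma-\gamma^{-1}$, so that $\iota(u)=-u$ and $|u|=r$.

Let $H$ be a free $A$-module of rank $2n$ with a perfect Hermitian form. A \emph{Lagrangian} is an isotropic direct summand $P$ of rank $n$. Its fibre $P_0$ at $T=0$ is a Lagrangian in the quadratic space $H_0$. We say that a norm on $H\otimes K$ is \emph{of symplectic type} if it has an orthonormal basis and the skew-Hermitian form $u^{-1}\langle\ ,\ \rangle$ is integral and perfect on its unit ball. This form then reduces to a symplectic form over $\F$. Given such a norm, define
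$$\ind(P)=v(x_1\wedge\cdots\wedge x_n),$$
where $x_1,\ldots,x_n$ is any $A$-basis of $P$.

\begin{prop}\label{indexformula}
If $H\otimes K$ has a norm of symplectic type, then any two Lagrangians $P,Q\subset H$ satisfy
$$d(P_0,Q_0)\equiv\ind(P)-\ind(Q)\pmod2.$$
\end{prop}

\begin{proof}
Since $2$ is invertible, a basis of a Lagrangian extends to a hyperbolic basis. So there is an automorphism $g$ of the Hermitian module $H$ with $gP=Q$. Its determinant is a unit of $A$, whose value at $T=0$ is $(-1)^{d(P_0,Q_0)}$. The constant term of a unit is its dominant term. Hence $\det g$ has residue $(-1)^{d(P_0,Q_0)}$ in $\F$.

The spaces $P\otimes K$ and $Q\otimes K$ meet the unit ball in isotropic direct summands over the valuation ring of $K$. By the same argument there is an automorphism $g'$ of the unit ball, preserving the form, which carries the first to the second. Its reduction is symplectic, so $\det g'$ has residue $1$.

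The unitary transformation $g'^{-1}g$ preserves $P\otimes K$. If $f$ is its determinant on that subspace, then its full determinant is $f/\iota(f)$. Comparing residues gives $d(P_0,Q_0)\equiv v(f)\pmod2$. Finally $g'$ preserves the norm, and $g$ takes a basis of $P$ to a basis of $Q$. So $v(f)=\ind(Q)-\ind(P)$.
\end{proof}

\subsection{The two Lagrangians}

From now on $V$ is as in Theorem \ref{parity}. We are free to enlarge $E$.

We may assume that $V$ has a self-dual stable lattice $M$. Indeed, let $L$ be maximal among the stable lattices with $L\subset L^\vee$. If $L^\vee/L$ had exponent $\varpi^a$ with $a\geq2$, then $L+\varpi^{a-1}L^\vee$ would be a larger one. So $\varpi L^\vee\subset L$, and after adjoining $\sqrt\varpi$ the lattice $L+\sqrt\varpi L^\vee$ is self-dual.

We may also assume that $D_\cris(V)$ has a self-dual complete $\varphi$-stable flag. (Choose an eigenline, pass to its orthogonal modulo itself, and repeat.) Let $D_1\subset\cdots\subset D_{2n}=D=D(V)$ be the corresponding triangulation, with characters $\delta_i$ and weights $k_i$. Write $i^*=2n+1-i$. Then $D_n$ is isotropic, $k_i+k_{i^*}=1$, and $\delta_i(p)\notin p^\Z$.

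By \S\ref{triangulations} and the snake lemma, $\psi-1$ is surjective on each $D_i$, and there are elements $y_i\in\HH_p(D_i)$ such that $y_1,\ldots,y_i$ is an $\Hol$-basis of $\HH_p(D_i)$ and
\begin{equation}\label{ybasis}
\Col(y_i)\equiv e_{\delta_i}\pmod{D_{i-1}}.
\end{equation}
For $r$ as in \S\ref{index}, put
$$H=A\otimes_\Lambda\HH_p(M),\qquad P=A\otimes_\Lambda\HH(M),\qquad Q=A\otimes_\Hol\HH_p(D_n).$$

\begin{lem}\label{lagrangians}
The module $H$ is free of rank $2n$, its Hermitian form is perfect, and $P$ and $Q$ are Lagrangians in it. The fibres at $T=0$ are $H_0=H^1(\Q_p,V)$, $P_0=H^1(G,V)$ and $Q_0=H^1(D_n)$.
\end{lem}

\begin{proof}
By \eqref{comparison}, $H$ is free on $y_1,\ldots,y_{2n}$ and $Q$ is the summand spanned by $y_1,\ldots,y_n$. The fibres at $\eta$ are $H^1(\Q_p,V_\eta)$ and $H^1((D_n)_\eta)$. The form is perfect on every fibre by Tate duality. It vanishes on every fibre of $Q$, because $D_n$ is isotropic. Hence it is perfect on $H$ and zero on $Q$.

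The groups $H^2(\Q_p,V_\eta)$ vanish for all $\eta$, so by duality the groups $H^0(\Q_p,V_\eta)$ do too. Complex conjugation reverses the sign of the pairing on $V$, so $\dim V^-=n$. By Lemma \ref{vanishing} and the Euler characteristic formula, every fibre $H^1(G,V_\eta)$ of $P$ has dimension $n$ and injects into the fibre of $H$. So $P$ is a direct summand of rank $n$. It is isotropic by global reciprocity, applied on each fibre.
\end{proof}

In particular $\dim H^1(G,V)=n$, which is the first assertion of Theorem \ref{parity}.

\subsection{A norm of symplectic type}\label{norm}

The reduction $\overline M=M/\varpi$ has a self-dual complete flag of submodules $\overline M_i$, constructed like the flag above. Its graded pieces $\xi_i$ are powers of $\omega$, with $\xi_i\xi_{i^*}=\omega$. Let $I$ be the set of $i$ for which $\xi_i$ is odd; it has $n$ elements. Let $\nu$ be the number of $i$ with $\xi_i=\omega$, which is also the number with $\xi_i=1$.

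We make three choices, and choose $r$ only afterwards. Bars denote reduction modulo $\varpi$.

\subsubsection*{Cohomology classes}
Choose $z_1,\ldots,z_{2n}\in\HH_p(M)$ such that $\bar z_i$ comes from an element of $\HH_p(\overline M_i)$ whose image in $\HH_p(\xi_i)$ is not torsion. This is possible because the obstructions to lifting lie in finite modules, which a power of $T$ kills. For $i\in I$ we can do better, by Lemmas \ref{vanishing} and \ref{characters}(2): we take $z_i\in\HH(M)$, with $\bar z_i\in\HH(\overline M_i)$ lifting a generator of $\HH(\xi_i)$.

Then $\Col(\bar z_i)$ lies in $\mathbf D(\overline M_i)$. Let $a_i$ be the $X$-adic valuation of its image in $\F((X))e_{\xi_i}$. By Lemma \ref{characters}, $a_i=c(\xi_i)$ for $i\in I$. By the same lemma and \S\ref{iwasawa},
\begin{equation}\label{grambar}
\langle\bar z_i,\bar z_l\rangle=0\quad\text{for } l<i^*,\qquad \operatorname{ord}_T\langle\bar z_i,\bar z_{i^*}\rangle=a_i+a_{i^*}.
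\end{equation}

The $z_i$ with $i\in I$ define a map $\Lambda^I\to\HH(M)$. The target has no $\varpi$-torsion and its reduction is $\HH(\overline M)$. By Lemma \ref{characters}(2), the reduced map is injective with cokernel of length $\nu$. So the map itself is injective, and its cokernel is free of rank $\nu$ over $\OO$. The characteristic polynomial $\Phi$ of $T$ on the cokernel reduces to $T^\nu$, and
\begin{equation}\label{charpoly}
\textstyle\bigwedge_{i\in I}z_i\ \text{ generates }\ \Phi\cdot\bigwedge^nP.
\end{equation}

\subsubsection*{A basis}
Choose a basis $b_1,\ldots,b_{2n}$ of $\mathbf D^\dagger(M)$ such that $\bar b_i$ lies in $\mathbf D(\overline M_i)$ and lifts $e_{\xi_i}$. In the basis $\bar b_i$, the matrices of $\gamma$, of $\sigma$, and of the vectors $\Col(\bar z_i)$ are triangular.

\subsubsection*{Exponents}
Choose integers $N_1<\cdots<N_{2n}$ with
$$N_i+N_{i^*}=1,\qquad(-1)^{N_i}=\xi_i(\sigma).$$
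These conditions are compatible, and they allow all gaps $N_{i+1}-N_i$ to be as large as we like. Put $e_i=X^{N_i}b_i$, and let $\mathcal L$ be the $\F[[X]]$-span of the $\bar e_i$. Large gaps make the off-diagonal entries of the three triangular matrices negligible. We can therefore arrange that
\begin{equation}\label{congruences}
\gamma\bar e_i-\bar e_i\in X^2\mathcal L,\qquad\sigma\bar e_i-\bar e_i\in X\mathcal L,\qquad X^{N_i-a_i}\Col(\bar z_i)-\bar\beta_i\bar e_i\in X\mathcal L
\end{equation}
for some $\beta_i\in\OO^\times$. For the diagonal entries we used $\gamma(X)/X\equiv1\pmod{X^2}$ and $\sigma(X)/X\equiv-1\pmod X$. We can also arrange that
\begin{equation}\label{gaps}
N_i+N_l-a_i-a_l\geq2\qquad\text{for } l>i^*.
\end{equation}

\subsubsection*{The radius}
Let $K_X$ be the field $K$ with the variable renamed $X$. For $r$ close to $1$, let $D_r$ be the $K_X$-vector space with basis $e_1,\ldots,e_{2n}$, that is, the restriction of $D$ to the circle $|X|=r$. It carries actions of $\gamma$ and $\sigma$, and a stable flag $D_{i,r}$. We give it the norm for which the $e_i$ are orthonormal.

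Suppose that $f$ is an overconvergent series with coefficients in $\OO$. If $\bar f\neq0$, then $|f|=r^{\operatorname{ord}\bar f}$ for all $r$ close to $1$. If $\bar f=0$, then $|f|$ is smaller than any given power of $r$ for all $r$ close to $1$. We apply this to the finitely many series occurring above, and fix $r$ accordingly. In particular $v(\Phi)=\nu$.

\begin{prop}\label{normprop}
For $r$ sufficiently close to $1$ the following hold.
\begin{enumerate}[\scshape(1)]
\item Letting $T$ act as $\theta$ makes $D_r$ a normed $K$-vector space, in which the $D_{i,r}$ are subspaces.
\item The map $\Col$ induces a $K$-linear isomorphism $H\otimes K\to D_r$. The resulting norm on $H\otimes K$ is of symplectic type, with orthonormal basis $w_i=T^{N_i-a_i}z_i$.
\item Every nonzero $z\in D_r$ satisfies $\|\sigma z-(-1)^{v(z)}z\|<\|z\|$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $|\gamma(X)/X-1|\leq\max(r^{p-1},|p|)<r$. By \eqref{congruences} we also have $\|\gamma e_i-e_i\|<r$. So $\gamma-1$ has operator norm at most $\epsilon r$ on $D_r$, for some $\epsilon<1$. Since $\theta-X=(1+X)(\gamma-1)$, we can write $\theta=X(1+\kappa)$ with $\|\kappa\|\leq\epsilon$. Hence $\theta$ is invertible, $\theta^{\pm1}$ preserve each $D_{i,r}$, and $\|\theta^a-X^a\|\leq\epsilon r^a$ for all $a\in\Z$. For $f\in K$ the operator $f(\theta)$ is therefore defined, and
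\begin{equation}\label{estimate}
\|f(\theta)z-f(X)z\|\leq\epsilon\,|f|\,\|z\|.
\end{equation}
This proves (1). By successive approximation, \eqref{estimate} also shows that an orthonormal basis of $D_r$ over $K_X$ is an orthonormal basis over $K$.

The generators $y_i$ of $\HH_p(D)$ are defined on a common annulus. So for $r$ close to $1$ the map $\Col$ takes $\HH_p(D)$ to $D_r$, and it is $\Hol$-linear by \eqref{equivariance} and continuity. By \eqref{congruences} and \eqref{estimate} we have $\|\Col(w_i)-\beta_ie_i\|<1$. Thus the $\Col(w_i)$ form an orthonormal basis, and $\Col$ is an isomorphism. Next,
$$|\langle w_i,w_l\rangle|=r^{N_i+N_l-a_i-a_l}\,|\langle z_i,z_l\rangle|,\qquad\langle z_i,z_l\rangle\in\Lambda.$$
For $l=i^*$ this equals $r$, by \eqref{grambar}. For $l<i^*$ it is less than $r$, because $\varpi$ divides $\langle z_i,z_l\rangle$. For $l>i^*$ it is less than $r$ by \eqref{gaps}. So the Gram matrix of $u^{-1}\langle\ ,\ \rangle$ is integral, and its reduction is antidiagonal and invertible. This proves (2).

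Finally $\|\sigma e_i-e_i\|<1$ by \eqref{congruences}, and $|\sigma(X)/X+1|<1$. All the terms of maximal norm in $z$ have degree $v(z)$ in $X$. This proves (3).
\end{proof}

\subsection{The two indices}

\begin{proof}[Proof of Theorem \ref{parity}]
We use the norm of Proposition \ref{normprop}. The $z_i$ are orthogonal, with $v(z_i)=a_i-N_i$. Since $\sum_{i\in I}a_i=\sum_{i\in I}c(\xi_i)=-\nu$, we obtain from \eqref{charpoly} that
$$\ind(P)=\sum_{i\in I}(a_i-N_i)-v(\Phi)=-2\nu-\sum_{i\in I}N_i\equiv n\pmod2,$$
because $N_i$ is odd for $i\in I$.

The norm of $y_1\wedge\cdots\wedge y_n$ is the product over $i\leq n$ of the distances from $y_i$ to the $K$-span of $y_1,\ldots,y_{i-1}$. The $D_{i,r}$ form a strictly increasing chain of $K$-subspaces, so $\Col$ identifies this span with $D_{i-1,r}$. In a space with an orthonormal basis, the distance to a subspace is attained. Let $z$ be an element of least norm in $\Col(y_i)+D_{i-1,r}$. By \eqref{ybasis},
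$$\sigma z\equiv\delta_i(-1)z=(-1)^{k_i}z\pmod{D_{i-1,r}}.$$
If $v(z)$ and $k_i$ had different parities, then $\frac12(-1)^{k_i}(\sigma z-(-1)^{v(z)}z)$ would lie in the same coset as $z$. It would have smaller norm, by Proposition \ref{normprop}(3). Hence $v(z)\equiv k_i$, and
$$\ind(Q)\equiv k_1+\cdots+k_n\pmod2.$$

Now put $R=H^1_f(\Q_p,V)$, so that $H^1_f(\Q,V)=P_0\cap R$. By \eqref{benois}, $d(Q_0,R)$ is the number of $i\leq n$ with $k_i\leq0$. Proposition \ref{indexformula} and \eqref{triangle} give
\begin{align*}
\dim(P_0\cap R)&\equiv n+d(P_0,Q_0)+d(Q_0,R)\\
&\equiv\sum_{i\leq n}k_i+\#\{i\leq n:k_i\leq0\}\equiv\sum_{i\leq n}\max(k_i,1-k_i)\pmod2.
\end{align*}
The numbers $\max(k_i,1-k_i)$ for $i\leq n$ are the positive Hodge--Tate weights of $V$.
\end{proof}

\section{The case of $\A_2$}\label{atwo}

We now take $p=3$. Put $L=\Q(\mu_3)$. A representation of $G$ is Eisenstein if and only if the simple constituents of its reduction are trivial on $\Gal(\overline\Q/L)$. All cohomology groups of varieties and stacks are taken over $\overline\Q$.

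\subsection{A hyperplane arrangement}

Let $Z\subset\mathbf A^4$ be the complement of the discriminant in the space of quintics $x^5+t_2x^3+t_3x^2+t_4x+t_5$. It carries the family of genus two curves $y^2=x^5+t_2x^3+\cdots+t_5$. Let $\TT$ be the local system given by their first cohomology with coefficients in $\Z_3$.

The $3$-torsion of this family is governed by the reflection group $G_{32}$ of Shephard and Todd. This is classical; see \cite{ccr} for explicit formulas. The group acts linearly on $\mathbf A^4$ over $L$. It has $40$ reflecting hyperplanes, each defined over $L$ and with stabilizer of order $3$, and its basic invariants have degrees $12$, $18$, $24$ and $30$. Let $U$ be the complement of the hyperplanes.

\begin{lem}\label{arrangement}
There is a finite \'etale cover $q\colon U\to Z$ over $L$ such that $q^*(\TT/3)^{\otimes2}$ is a constant sheaf on $U$ over $L$.
\end{lem}

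\begin{proof}
By \cite{os}, a Shephard group has the same discriminant as the associated Coxeter group, for suitable basic invariants. The Coxeter group of $G_{32}$ is $S_5$. So over $\C$ there is an isomorphism from $\mathbf A^4/G_{32}$ to the space of quintics which matches the discriminant hypersurfaces, and which is graded once the degrees of the invariants are divided by $6$.

Such isomorphisms form a torsor under the group of graded automorphisms of the space of quintics which preserve the discriminant hypersurface. This group is $\mathbf G_m$. Indeed, any such automorphism lifts to the space of ordered roots, which is the universal cover ramified to order two along the discriminant. The lift commutes with scaling, so it is linear, and it normalizes $S_5$. All automorphisms of $S_5$ are inner, so the lift is a scalar times a permutation. By Hilbert's Theorem 90 the torsor has a point over $L$. We obtain a quotient map $q\colon\mathbf A^4\to\mathbf A^4$ over $L$, with $q^{-1}(Z)=U$. It is \'etale on $U$ and ramified to order three along each hyperplane.

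The local monodromy of $\TT/3$ around the discriminant is a transvection, so it has order three. By purity of the branch locus, $q^*(\TT/3)$ extends to a local system on $\mathbf A^4$. It is therefore pulled back from a representation $\tau$ of $\Gal(\overline\Q/L)$, its stalk at the origin. The group $G_{32}$ acts on this stalk and commutes with the Galois action. It acts through the geometric monodromy group of $\TT/3$ on $Z$.

That group is generated by the transvections in a chain of four vanishing cycles, which form a basis. A nonzero invariant subspace, over any extension of $\F_3$, pairs nontrivially with one of them. So it contains that one, and then all four. Hence the action is absolutely irreducible, and Galois acts on $\tau$ by scalars. The only scalars are $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eisenstein}]
We may assume that $a+b$ is even, since otherwise the cohomology is zero. The representations are unramified outside $3$ \cite{faltingschai}, \cite[\S4]{petersen}. So we need only consider the constituents of their reductions.

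By \cite{brieskorn}, the ring $H^\bullet(U,\F_3)$ is generated by the Kummer classes of the $40$ linear forms. So $\Gal(\overline\Q/L)$ acts trivially on it. By Lemma \ref{arrangement} the same holds for $H^i(U,q^*\TT^{\otimes(a+b)}/3)$, and hence for its submodule $H^i(U,q^*\TT^{\otimes(a+b)})/3$. Since $\V_{a,b}$ is a summand of $\TT^{\otimes(a+b)}\otimes\Q_3$, the reduction of $H^i(U,\V_{a,b})$ has only trivial constituents over $L$.

The stack of genus two curves with a Weierstrass point is $[Z/\mathbf G_m]$. So the locus in $Z$ where the discriminant equals $1$ is a finite \'etale cover of $\M_2$, and so is its preimage in $U$. It follows that $H^i(\M_2,\V_{a,b})$ injects into $H^i(U,\V_{a,b})$. By Poincar\'e duality the assertion holds for $H^i_c(\M_2,\V_{a,b})$.

The complement of $\M_2$ in $\A_2$ is the symmetric square of $\A_1$. By the K\"unneth formula, its cohomology with coefficients in $\V_{a,b}$ is built from tensor products of Tate classes and representations $\rho_f$ of level one. These are Eisenstein at $3$ \cite{serre}. The long exact sequence of compactly supported cohomology finishes the proof.
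\end{proof}

\subsection{The proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Put $(a,b)=(j+k-3,k-3)$. There are no Yoshida lifts in level one, so $F$ is of general type, and $\rho_F$ occurs in the inner cohomology $H^3_!(\A_2,\V_{a,b})$ \cite[\S4]{petersen}. By Theorem \ref{eisenstein}, all its Tate twists are Eisenstein.

After adding a level structure prime to $3$, the inner cohomology is a subquotient of $H^w$ of a compactified fibre power of the universal abelian surface, which is smooth and projective over $\Z_3$ \cite[Chapter VI]{faltingschai}. So $\rho_F$ is crystalline, and its Frobenius eigenvalues are Weil numbers of weight $w$ \cite{katzmessing}. As $w$ is odd, none of them lies in $3^\Z$. The representation $\rho_F$ is symplectic with multiplier $\chi^{-w}$ \cite{weissauer}.

Thus $V_F$ satisfies the hypotheses of Theorem \ref{parity} with $n=2$. Its positive Hodge--Tate weights are
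$$\tfrac j2+k-1\qquad\text{and}\qquad\tfrac j2+1,$$
whose sum $j+k$ has the parity of $k$. So $H^1_f(\Q,V_F)$ is a subspace of a plane, and its dimension is congruent to $k$ modulo $2$. This proves (1) and (2).

For every $m$, Lemma \ref{vanishing} gives $H^2(G,\rho_F(m))=0$. The condition on Frobenius eigenvalues shows that $H^0(\Q_3,\rho_F(m))$ and $H^2(\Q_3,\rho_F(m))$ vanish. Hence $H^1(G,\rho_F(m))$ has dimension two, and it injects into the $4$-dimensional space $H^1(\Q_3,\rho_F(m))$. For $m\leq0$ there are no positive Hodge--Tate weights, so no nonzero local class is crystalline. For $m\geq w+1$ there are four, so every local class is crystalline. This proves (3).
\end{proof}

\begin{thebibliography}{Burungale et al.\ 2025}

\bibitem[Bella\"iche--Chenevier 2009]{bc} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

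\bibitem[Benois 2011]{benois} D. Benois, A generalization of Greenberg's $\mathcal L$-invariant, \emph{Amer. J. Math.} \textbf{133} (2011).

\bibitem[Bloch--Kato 1990]{bk} S. Bloch and K. Kato, $L$-functions and Tamagawa numbers of motives, in \emph{The Grothendieck Festschrift} I, Birkh\"auser, 1990.

\bibitem[Brieskorn 1973]{brieskorn} E. Brieskorn, Sur les groupes de tresses, S\'eminaire Bourbaki, exp.\ 401, Lecture Notes in Math. \textbf{317} (1973).

\bibitem[Burungale et al.\ 2025]{bkno} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, A local sign decomposition for symplectic self-dual Galois representations of rank two, preprint, 2025.

\bibitem[Calegari et al.\ 2020]{ccr} F. Calegari, S. Chidambaram and D. P. Roberts, Abelian surfaces with fixed $3$-torsion, in \emph{ANTS XIV}, Open Book Series \textbf{4} (2020).

\bibitem[Chenevier 2013]{chenevier} G. Chenevier, Sur la densit\'e des repr\'esentations cristallines de $\Gal(\overline\Q_p/\Q_p)$, \emph{Math. Ann.} \textbf{355} (2013).

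\bibitem[Cherbonnier--Colmez 1998]{cc98} F. Cherbonnier and P. Colmez, Repr\'esentations $p$-adiques surconvergentes, \emph{Invent. Math.} \textbf{133} (1998).

\bibitem[Cherbonnier--Colmez 1999]{cc99} F. Cherbonnier and P. Colmez, Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local, \emph{J. Amer. Math. Soc.} \textbf{12} (1999).

\bibitem[Faltings--Chai 1990]{faltingschai} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Greenberg--Vatsal 2000]{gv} R. Greenberg and V. Vatsal, On the Iwasawa invariants of elliptic curves, \emph{Invent. Math.} \textbf{142} (2000).

\bibitem[Jin 2026]{jin} S. Jin, Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists, arXiv:2612.28377.

\bibitem[Kato 2004]{kato} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, Ast\'erisque \textbf{295} (2004).

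\bibitem[Katz--Messing 1974]{katzmessing} N. Katz and W. Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, \emph{Invent. Math.} \textbf{23} (1974).

\bibitem[Kedlaya et al.\ 2014]{kpx} K. Kedlaya, J. Pottharst and L. Xiao, Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, \emph{J. Amer. Math. Soc.} \textbf{27} (2014).

\bibitem[Liu 2008]{liu} R. Liu, Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring, \emph{Int. Math. Res. Not.} (2008).

\bibitem[Loeffler--Zerbes 2020]{lz} D. Loeffler and S. L. Zerbes, On the Bloch--Kato conjecture for $\mathrm{GSp}(4)$, preprint, 2020.

\bibitem[Nakamura 2017]{nakamura} K. Nakamura, Local $\varepsilon$-isomorphisms for rank two $p$-adic representations of $\Gal(\overline\Q_p/\Q_p)$ and a functional equation of Kato's Euler system, \emph{Camb. J. Math.} \textbf{5} (2017).

\bibitem[Nekov\'a\v r 2006]{nekovarselmer} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

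\bibitem[Nekov\'a\v r 2007]{nekovarparity} J. Nekov\'a\v r, On the parity of ranks of Selmer groups III, \emph{Doc. Math.} \textbf{12} (2007).

\bibitem[Neukirch et al.\ 2008]{nsw} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[Orlik--Solomon 1988]{os} P. Orlik and L. Solomon, Discriminants in the invariant theory of reflection groups, \emph{Nagoya Math. J.} \textbf{109} (1988).

\bibitem[Petersen 2015]{petersen} D. Petersen, Cohomology of local systems on the moduli of principally polarized abelian surfaces, \emph{Pacific J. Math.} \textbf{275} (2015).

\bibitem[Poonen--Rains 2012]{pr} B. Poonen and E. Rains, Random maximal isotropic subspaces and Selmer groups, \emph{J. Amer. Math. Soc.} \textbf{25} (2012).

\bibitem[Pottharst--Xiao 2014]{px} J. Pottharst and L. Xiao, On the parity conjecture in finite-slope families, preprint, 2014.

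\bibitem[Scholl 1990]{scholl} A. J. Scholl, Motives for modular forms, \emph{Invent. Math.} \textbf{100} (1990).

\bibitem[Serre 1975]{serre} J.-P. Serre, Valeurs propres des op\'erateurs de Hecke modulo $\ell$, Ast\'erisque \textbf{24--25} (1975).

\bibitem[Skinner--Urban 2006]{su} C. Skinner and E. Urban, Vanishing of $L$-functions and ranks of Selmer groups, in \emph{Proceedings of the ICM, Madrid 2006}, vol.\ II.

\bibitem[Sweeting 2025]{sweeting} N. Sweeting, On the Bloch--Kato conjecture for some four-dimensional symplectic Galois representations, arXiv:2503.19226.

\bibitem[Weissauer 2005]{weissauer} R. Weissauer, Four dimensional Galois representations, Ast\'erisque \textbf{302} (2005).

\end{thebibliography}

\end{document}
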